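# Intervals of localized spectrum for the skew-shift at every coupling

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=e^{2\pi it}$. For continuous $f:\mathbb T\to\mathbb R$, $\alpha\in\mathbb T$ and $\omega=(x,y)\in\mathbb T^2$, consider on $\ell^2(\mathbb Z)$
$$(H\psi)(j)=\psi(j+1)+\psi(j-1)+f(y_j)\psi(j),\qquad y_j=y+jx+j^2\alpha .$$
Here $y_j=y_0\circ T^j$ for the skew-shift $T(x,y)=(x+2\alpha,\,y+x+\alpha)$. The coupling is absorbed into $f$: Krüger's operator $h\Delta+f(\alpha n^2)$ corresponds to the function $f/h$ and $\omega=0$. For irrational $\alpha$ the spectrum $\Sigma$ is independent of $\omega$. Let $L$ be the Lyapunov exponent.

The central conjecture (see [B1, Ch. 15] and [K1]) is that at **every** coupling $H$ behaves like the Anderson model: $\Sigma$ has no gaps, $L>0$, and the eigenfunctions are localized. The best previous results known to me are the following.

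* **Large coupling.** Positivity of $L$ goes back to Herman. Bourgain, Goldstein and Schlag [BGS] proved localization for most parameters, and Krüger [K1] proved that $\Sigma$ contains intervals. The interval theorem of Goldstein, Schlag and Voda [GSV] for multi-frequency shifts also needs large coupling.
* **Small coupling.** For the cosine, Bourgain [B2] obtained some point spectrum, with closure of positive measure, for a small set of frequencies depending on the coupling. Han, Lemm and Schlag [HLS] reduced positivity of $L$ to finite-size conditions, which remain unverified.
* **Higher degree.** For $f(\alpha n^d)$ with $d$ large depending on the coupling, $L>0$ for most energies [B3, K2].

For generic continuous sampling functions on $\mathbb T^2$, by contrast, the spectrum is a Cantor set [ABD].

Call a nonempty open interval $I$ a **localization interval** if

1. $I\subset\Sigma$;
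2. $\inf_I L>0$;
3. for almost every $\omega$, $H$ has pure point spectrum in $I$ with exponentially decaying eigenfunctions.

**Theorem A.** *Let $f$ be real-analytic and nonconstant, of any size. There is a set $\mathcal A(f)\subset\mathbb T$ of full measure such that $H$ has a localization interval for every $\alpha\in\mathcal A(f)$.*

At weak coupling these intervals are not confined to the spectral edges.

**Theorem B.** *Let $f$ be as above, $\alpha$ irrational, and $J\subset(-2,2)$ a nonempty open interval. There is $\lambda_0>0$ such that $J$ contains a localization interval for $\lambda f$ whenever $0<|\lambda|<\lambda_0$ and $\alpha\in\mathcal A(\lambda f)$.*

So along any prescribed sequence $\lambda\to0$, for almost every $\alpha$, the localization intervals become dense in $[-2,2]$.

**Theorem C.** *(a) If $f$ is continuous, nonconstant and of bounded variation, then for almost every $\alpha$ the set $\{E\in\Sigma:L(E)>0\}$ has positive measure.*

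*(b) If $f$ is a nonconstant trigonometric polynomial and $d\ge3$, then for **every** irrational $\alpha$ the spectrum of $\Delta+f(\alpha n^d)$ contains an interval, and $L>0$ on a subset of that interval of positive measure.*

Theorem A gives all three conjectured properties on an interval of energies, with no condition on the coupling. I do not prove them at all energies, and for $d=2$ the proof does not identify a particular $\alpha$.

**Method.** We study the covariance $\Phi(z)$, per unit length, between $\log\det(z-H)$ and a Weyl sum. It is a nonzero function in the Hardy space $H^2$. It is real in spectral gaps, and purely imaginary almost everywhere on $\{L=0\}$. Since $\Phi^2$ cannot be real almost everywhere, there is spectrum with $L>0$. Near almost every such energy we show that $\Phi$ is continuous, so the condition $\operatorname{Im}\Phi\ne0$ excludes gaps on a whole interval.

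The functional $D$ used below is one of the known invariant distributions of the skew-shift (Katok, Flaminio–Forni). Lemma 3 is a form of Johnson's gap labelling. Sections 5 and 7 build on ideas from [BG], [BGS] and [K1].

### Notation

$\mathbb E$ denotes integration over $\omega$, and $R=2+\|f\|_\infty$. For an interval $\Lambda\subset\mathbb Z$, let $H_\Lambda$ be the restriction of $H$, and put $P_\Lambda(z)=\det(z-H_\Lambda)$ and $G_\Lambda(z)=(H_\Lambda-z)^{-1}$. The subscript $n$ stands for $[0,n-1]$. Let $N_n(E)$ be the number of eigenvalues of $H_n$ that are at most $E$, and let $g_z=(H-z)^{-1}(0,0)$.

Let $A_n(z,\omega)$ be the transfer matrix across $[0,n-1]$. Put $u_n=n^{-1}\log\|A_n\|$ and $L_n=\mathbb Eu_n$, so that $L=\lim L_n=\inf L_n$.

Up to sign, the entries of $A_n$ are the determinants $P_\Lambda$ obtained by deleting neither, one or both endpoints of $[0,n-1]$. Deleting an endpoint multiplies $P_\Lambda$ by a diagonal entry of $-G_\Lambda$. Hence
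$$|P_n|\le\|A_n\|\le|P_n|\,(1+|m_1|+|m_2|+|m_1m_3|),\tag{1.1}$$
where the $m_i$ are Cauchy transforms of probability measures. Since $|P_\Lambda(E)|\le|P_\Lambda(E+i\eta)|$, we also have
$$\|A_n(E)\|\le(1+1/\eta)^2|P_n(E+i\eta)|.\tag{1.2}$$
For $\Lambda=[b_-,b_+]$ and $i\le j$, Cramer's rule gives
$$|G_\Lambda(i,j)|=|P_{[b_-,i-1]}P_{[j+1,b_+]}|/|P_\Lambda|.\tag{1.3}$$

## 2. The covariance exists

In Sections 2 and 3, $f$ is continuous and of bounded variation. A *test function* is a real trigonometric polynomial $\phi$ of mean zero. For $j\ne k$ the pair $(y_j,y_k)$ is uniformly distributed on $\mathbb T^2$. Thus $S_n=\sum_{j=0}^{n-1}\phi(y_j)$ satisfies
$$\mathbb ES_n=0,\qquad \mathbb ES_n^2=n\|\phi\|_2^2.\tag{2.1}$$
Define
$$\kappa_n(E)=n^{-1}\mathbb E[S_nN_n(E)].$$
This function is supported in $[-R,R]$. Since $\int_{-R}^RN_n\,dE=nR-\operatorname{tr}H_n$,
$$\int\kappa_n\,dE=-\int_{\mathbb T}f\phi.\tag{2.2}$$
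For finite $\Lambda\subset\mathbb Z$ put $D_\Lambda F=\sum_{j\in\Lambda}\mathbb E[F\phi(y_j)]$.

**Lemma 1.** *Let $F(\alpha,x,y,E)\in L^2(\mathbb T^3\times[-R,R])$ and $B\ge1$. Suppose $\|F\|_2\le1$ and $\|F(\alpha+s,\cdot)-F\|_2^2\le B|s|$ for all $s$. Then for all finite $\Lambda$,*
$$\|D_\Lambda F\|_{L^2(d\alpha\,dE)}\le C_\phi B^{1/4}.$$
*Moreover $D_{[-b,b']}F$ converges in this norm as $b,b'\to\infty$.*

*Proof.* By linearity take $\phi(t)=e(-lt)$ with $l\neq0$. Expand $F=\sum c(k,p,q)e(k\alpha+px+qy)$, with coefficients in $L^2(dE)$. Then
$$D_\Lambda F=\sum_{j\in\Lambda}\sum_kc(k,lj,l)\,e((k-lj^2)\alpha).$$
Suppose first that only frequencies $|k|\le K$ occur, where $K\ge1$. An interval of length $2K$ contains $O(\sqrt K)$ squares, so each value of $k-lj^2$ occurs $O(\sqrt K)$ times. Parseval and Cauchy–Schwarz give
$$\|D_\Lambda F\|^2\le C\sqrt K\sum_{j\in\Lambda}\sum_k\|c(k,lj,l)\|^2.\tag{2.3}$$

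In general write $F=\sum_{i\ge0}F_i$, where $F_0$ has frequencies $|k|\le B$ and $F_i$ has frequencies $2^{i-1}B<|k|\le2^iB$. The hypotheses, with $s=2^{-i-1}/B$, give $\|F_i\|_2^2\le2^{-i}$. Hence
$$\|D_\Lambda F\|\le C\sum_i(2^iB)^{1/4}2^{-i/2}\le CB^{1/4}.$$
Convergence holds for each $F_i$ by (2.3), and then for $F$ by dominated convergence. ∎

**Proposition 2.** *There is a sequence $n\to\infty$ along which, for almost every $\alpha$ and every test function $\phi$, $\kappa_n$ converges in $L^2(dE)$ to a function $\kappa=\kappa^\phi$.*

*Proof.* Put $\xi_m=N_{2m}-N_m-N_m\circ T^m$. Cutting a bond is a perturbation with one positive and one negative eigenvalue, so $|\xi_m|\le1$.

For two potentials $V,V'$ we have
$$\int|N_n(E;V)-N_n(E;V')|\,dE\le\sum_{j=0}^{n-1}|V(j)-V'(j)|.$$
To see this, change one site at a time and use monotonicity of the eigenvalues together with the trace. Also $\|f(\cdot+j^2s)-f\|_1\le \operatorname{Var}(f)j^2|s|$. Therefore
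$$\|\xi_m(\alpha+s,\cdot)-\xi_m\|_2^2\le2\|\xi_m(\alpha+s,\cdot)-\xi_m\|_1\le Cm^3|s|.$$
Lemma 1 gives $\|D_\Lambda\xi_m\|\le Cm^{3/4}$.

For $n$ a power of two, repeated bisection gives
$$N_n=\sum_{t=0}^{n-1}N_1\circ T^t+\sum_{m=1,2,4,\dots,n/2}\ \sum_{t\in2m\mathbb Z\cap[0,n)}\xi_m\circ T^t.$$
As $N_1$ depends only on $y_0$, it follows that
$$\kappa_n=\kappa_1+\sum_{m=1,2,4,\dots,n/2}\frac1{2m}\ \operatorname*{Avg}_{t\in2m\mathbb Z\cap[0,n)}D_{[-t,n-t)}\xi_m.\tag{2.4}$$
For fixed $m$, the average converges as $n\to\infty$ by Lemma 1. The $m$-th term has norm at most $Cm^{-1/4}$, which is summable over powers of two. Thus $\kappa_{2^k}$ converges in $L^2(d\alpha\,dE)$. Pass to a diagonal subsequence over a countable basis of test functions. ∎

## 3. A Hardy space argument

Fix an irrational $\alpha$ for which Proposition 2 holds. For $\operatorname{Im}z>0$ put
$$\Phi(z)=\int\frac{\kappa(E)\,dE}{z-E},\qquad \Phi_n(z)=\int\frac{\kappa_n(E)\,dE}{z-E}=\frac1n\mathbb E\big[S_n\operatorname{tr}\log(z-H_n)\big].$$
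Along the chosen sequence, $\Phi_n\to\Phi$ in $H^2$ of the upper half-plane. For almost every $E$,
$$\operatorname{Im}\Phi(E+i0)=-\pi\kappa(E),\qquad \operatorname{Re}\Phi_n(E+i0)=n^{-1}\mathbb E[S_n\log|P_n(E)|].\tag{3.1}$$

**Lemma 3.** *$\kappa=0$ almost everywhere outside $\Sigma$.*

*Proof.* Let $E\notin\Sigma$. By Johnson's theorem [J] the cocycle is uniformly hyperbolic, so it has a continuous invariant line field on $\mathbb T^2$. Lift its angle to a function $\vartheta=\ell+\vartheta_0$ on $\mathbb R^2$, with $\ell$ linear and $\vartheta_0$ continuous and periodic.

The one-step matrix is a rotation by $\pi/2$ followed by a shear. Its action on angles therefore has a natural lift $\widetilde A_\omega:\mathbb R\to\mathbb R$, continuous and periodic in $\omega$. By invariance and connectedness there is a fixed integer $p$ with
$$\widetilde A_\omega(\vartheta)-\vartheta=(\ell\circ T-\ell)+(\vartheta_0\circ T-\vartheta_0)+\pi p.$$
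The left side is periodic in $\omega$. So the affine function $\ell\circ T-\ell$ is periodic, hence constant.

The angle gained in $n$ steps is therefore $cn+O(1)$, uniformly in $\omega$. By Sturm oscillation theory it is also $\pi(n-N_n(E))+O(1)$. Thus $N_n(E)=c'n+O(1)$, and (2.1) gives $\kappa_n(E)=O(n^{-1/2})$. ∎

**Lemma 4.** *$\operatorname{Re}\Phi(E+i0)=0$ for almost every $E$ with $L(E)=0$.*

*Proof.* We use the following result of Kotani theory [S, DS]. For almost every $E$ with $L(E)=0$ there is a measurable $M:\mathbb T^2\to SL(2,\mathbb R)$ with $\|M\|\in L^2$ and $M(T\omega)A_1(E,\omega)M(\omega)^{-1}\in SO(2)$.

For such $E$ we have $\|A_n\|\le\|M\circ T^n\|\,\|M\|$. So, up to a null set, $\{L=0\}$ is covered by the sets
$$Z_k=\{E\in[-R,R]:\ \sup_n\mathbb E\log^2\|A_n(E)\|\le k\}.$$
Boole's identity $|\{|m_i|>t\}|=2/t$ and (1.1) give $\int_{-R}^R\log^2(\|A_n\|/|P_n|)\,dE\le C$, uniformly in $n$ and $\omega$. Hence $\int_{Z_k}\mathbb E\log^2|P_n|\,dE\le C_k$. By (2.1) and (3.1), $\|\operatorname{Re}\Phi_n\|_{L^2(Z_k)}=O(n^{-1/2})$. ∎

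Put $W^\phi=\{E:\ L(E)>0,\ \kappa^\phi(E)\ne0\}$. By Lemma 3, $W^\phi\subset\Sigma$ up to a null set.

**Proposition 5.** *If $J$ is an open interval with $|W^\phi\cap J|=0$, then $\Phi^2$ continues analytically across $J$ and is real on $J$. If $\int f\phi\neq0$, then $|W^\phi|>0$.*

*Proof.* Since $\Phi^2\in H^1$, the function $\operatorname{Im}\Phi^2$ is the Poisson integral of its boundary values $-2\pi\kappa\operatorname{Re}\Phi$. By Lemma 4 these vanish almost everywhere outside $W^\phi$. Schwarz reflection gives the first claim.

If $|W^\phi|=0$, then $\operatorname{Im}\Phi^2\equiv0$. So $\Phi\equiv0$ and $\kappa=0$. By (2.2), this forces $\int f\phi=0$. ∎

A nonconstant $f$ has a test function with $\int f\phi\ne0$. **This proves Theorem C(a).**

## 4. Proof of Theorem C(b)

In this section only, let $\omega=(x_0,\dots,x_{d-1})\in\mathbb T^d$ and $y_j=\alpha j^d+\sum_{i<d}x_ij^i$. The shift $j\mapsto j+1$ induces a minimal, uniquely ergodic affine map $T$. Formulas (2.1), (2.2) and (2.4) are unchanged.

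Fix $E$. The determinant $P_m(E)$ is a nonzero trigonometric polynomial on $\mathbb T^d$, as its top coefficient in $x_0$ shows. It is therefore nonzero almost surely, so each $\kappa_m$ is continuous in $E$.

The three determinants associated with $\xi_m$ have degree $O(m^3)$ in $x_2$. So for almost every value of the other variables, $F=\xi_m(E)$ has $O(m^3)$ jumps in $x_2$. Thus
$$\|F(x_2+s,\cdot)-F\|_2^2\le B|s|,\qquad B=Cm^3,$$
uniformly in $E$.

Decompose $F=\sum F_i$ according to the $x_2$-frequency, as in Lemma 1. Up to a phase, $\mathbb E[Fe(-ly_j)]$ is the Fourier coefficient of $F$ at $l(1,j,\dots,j^{d-1})$. At most $C(2^iB)^{1/2}$ of these distinct frequencies belong to $F_i$. Hence
$$\sum_j|\mathbb E[F\phi(y_j)]|\le C\sum_i(2^iB)^{1/4}2^{-i/2}\le Cm^{3/4},$$
and the tails of this series are small uniformly in $E$.

By (2.4), $\kappa_{2^k}$ converges uniformly to a continuous function $\kappa$. Section 3 applies verbatim. The open set $\{\kappa\ne0\}$ lies in $\Sigma$ by Lemma 3. When $\int f\phi\neq0$, it meets $\{L>0\}$ in positive measure by Proposition 5. ∎

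## 5. Large deviations without large coupling

From now on $f$ is analytic and $\alpha$ is of Roth type: $\|q\alpha\|\ge c_\varepsilon q^{-1-\varepsilon}$ for all $\varepsilon>0$ and $q\ge1$. Almost every $\alpha$ is of this type. Constants appearing as powers are absolute.

We use the following standard facts; see [B1, Ch. 9] for (S). The degree of a semialgebraic set is the number of defining polynomials times their maximal degree.

**(S)** In bounded dimension, boundedly many sections, projections and Boolean operations turn semialgebraic sets of degree $\le B$ into sets of degree $\le B^C$. Such a set meets a line in at most $B^C$ intervals. If it lies in $[0,1]^2$, its boundary meets at most $B^C/\rho$ squares of the $\rho$-grid. In particular, if it contains no square of side $\rho$, its area is at most $B^C\rho$.

**(P)** For large $n$ and $|j|\le n$, the function $f(y_j)$ is within $e^{-n^2}$ of a real polynomial in $(\alpha,x,y)\in[0,1]^3$ of degree $\le n^C$. (Truncate the Fourier series, then the Taylor series.)

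**(E)** If $\Omega\subset[0,1]^2$ has degree $\le B$, then uniformly in $\omega$,
$$\#\{0\le k<K:T^k\omega\in\Omega\}=K|\Omega|+O_\alpha(B^CK^{1-c}).$$
The same holds for the points $(\{x+2k\alpha\},k/K)$. For rectangles this follows from the Weyl and Erdős–Turán–Koksma inequalities. The boundary estimate in (S) gives the general case.

Let $\mathcal N$ be the integrated density of states. By the Thouless formula,
$$\nu(E,\eta):=\eta\,\partial_\eta L(E+i\eta)=\int\frac{\eta^2\,d\mathcal N(t)}{(E-t)^2+\eta^2}=\eta\operatorname{Im}\mathbb Eg_{E+i\eta}.$$
This is increasing in $\eta$, and $L(E+i\eta)\downarrow L(E)$ as $\eta\downarrow0$.

Fix $\gamma>0$. Call $\omega$ **$\theta$-good** at scale $n$ and energy $z$ if, for some $\Lambda=[b_-,b_+]$ with $b_-\in\{-n,1-n\}$ and $b_+\in\{n-1,n\}$,
$$\max_{i,j}|G_\Lambda(i,j)|\le\theta e^{\gamma n},\qquad |G_\Lambda(0,b_-)|+|G_\Lambda(0,b_+)|\le\theta e^{-\gamma n}.$$
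For $\theta\le2$ and large $n$, a perturbation of $H-z$ of norm at most $2e^{-4\gamma n}$ changes $G_\Lambda$ by $O(n^2e^{-2\gamma n})$. It therefore turns $\theta$-good into $(\theta+1)$-good. We call this *stability*.

**Lemma 6.** *There are absolute $a,\sigma\in(0,1)$ with the following property. Put $\eta_n=\exp(-n^a)$. Suppose $n\ge n_0(f,\alpha,\gamma)$, $|E|\le R+1$, and*
$$\nu(E,\eta_n)\le n^{-2},\qquad L(E+i\eta_n)\ge2\gamma.\tag{5.1}$$
*Then, outside a set of measure $e^{-n^\sigma}$, $\omega$ is $1$-good at scale $n$ and energy $E$, and $\|A_{2n+1}(E,T^{-n}\omega)\|\ge e^{\gamma n}$. Moreover*
$$\eta\,\mathbb E|g_{E+i\eta}|\le2e^{-n^\sigma}\qquad(0<\eta\le e^{-4\gamma n}).\tag{5.2}$$

*Proof.* Write $L_*=L(E+i\eta_n)$ and $m=2n+1$.

*Step 1: a uniform upper bound.* At $z=E+i\eta$, the formula for the determinant of a rank-two perturbation gives $|P_k|\,|P_k\circ T^k|\le(1+1/\eta)^2|P_{2k}|$. Take logarithms and expectations, iterate over $k=\ell,2\ell,4\ell,\dots$, and use (1.2). This yields
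$$L_\ell(E)\le L(E+i\eta)+4\ell^{-1}\log(1+1/\eta).$$
For $\ell=\lceil n^{2a}\rceil$ we get $L_\ell(E)\le L_*+Cn^{-a}$.

Submultiplicativity gives $\log\|A_k\|\le C\ell+\sum_{t<k}u_\ell\circ T^t$. By (P), $u_\ell$ is within $e^{-\ell}$ of a bounded function whose superlevel sets have degree $\le\ell^C$. Apply (E) to these sets and integrate over the level. If $a$ is small enough, we obtain
$$\log\|A_k(E,\omega)\|\le kL_*+C_1n^{1-a}\qquad(0\le k\le m,\ \omega\in\mathbb T^2).\tag{5.3}$$

*Step 2: the mean.* For a large constant $C_0$, replacing $E$ by $E+ie^{-C_0n}$ changes $u_m$ by at most $1/n$. Hence
$$L_m(E)\ge L(E+ie^{-C_0n})-1/n\ge L_*-C_0n\,\nu(E,\eta_n)-1/n\ge L_*-C/n.$$
So $w=L_*+C_1n^{-a}-u_m(E)$ satisfies $w\ge0$ and $\mathbb Ew\le Cn^{-a}$.

*Step 3: local means.* Let $X\subset\mathbb T$ be an interval of length $1/n$. By the Roth condition, the strips $T^t(X\times\mathbb T)=(X+2t\alpha)\times\mathbb T$ are disjoint for $0\le t\le n^{1-a/2}$. For these $t$ we also have $|w\circ T^t-w|\le Ct/n\le Cn^{-a/2}$. Averaging over $t$ gives
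$$n\int_{X\times\mathbb T}w\le Cn^{-a/2}.$$
Use the coordinates $(nx,y)$ and put $r=n^{-a/6}$. In these coordinates every square of side $r$ contains a point $p$ with $w(p)\le Cr$.

*Step 4: Cartan's estimate.* For a real unit vector $v$, the function $\zeta\mapsto-w(p+\zeta v)$ is subharmonic and uniformly bounded on a strip of width independent of $n$. It is nonpositive on the real axis. By the three-lines theorem it is at most $C|\operatorname{Im}\zeta|$. Thus it is at most $Cr$ on $|\zeta|<10r$, and at least $-Cr$ at $\zeta=0$.

Cartan's estimate says that a subharmonic $U\le0$ on $|\zeta|<10$ with $U(0)\ge-1$ satisfies $|\{s\in[-2,2]:U(s)<-t\}|\le Ce^{-ct}$. Rescale, apply this in each direction $v$, and integrate in polar coordinates. We find that $w>\sqrt r$ on a proportion at most $C\exp(-c/\sqrt r)$ of each square. With $\sigma=a/13$,
$$|\{\omega:u_m(E,\omega)<L_*-\sqrt r\}|\le e^{-n^\sigma}.$$

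*Step 5: Green's functions.* Suppose $T^{-n}\omega$ is outside this exceptional set. Then one of the four admissible intervals $\Lambda$ has $|P_\Lambda|\ge\frac12e^{m(L_*-\sqrt r)}$. By (1.3) and (5.3),
$$|G_\Lambda(i,j)|\le e^{-L_*|i-j|+o(n)}.$$
As $L_*\ge2\gamma$, the first two conclusions follow.

For such $\omega$ and $\eta\le e^{-4\gamma n}$, stability and the resolvent identity give $\eta|g_{E+i\eta}|\le2\eta e^{\gamma n}+2e^{-\gamma n}$. For all other $\omega$ we have $\eta|g_{E+i\eta}|\le1$. This proves (5.2). ∎

**Proposition 7.** *For almost every $E_0\in[-R,R]$ with $L(E_0)>0$, there are an open interval $I\ni E_0$, a rational $\gamma>0$ and an integer $n_1$ such that (5.1) holds for all $E\in I$ and $n\ge n_1$. In particular, $L\ge2\gamma$ on $I$.*

*Proof.* By Fatou's theorem, $\nu(E_0,\eta)=O(\eta)$ for almost every $E_0$. Choose a rational $0<\gamma<L(E_0)/3$, an integer $q\ge2/a$, and $n_1$ large. By continuity there is an interval $I\ni E_0$ on which $L(E+i\eta_{n_1})>3\gamma$ and $\nu(E,\eta_n)\le n^{-2}$ for $n_1\le n\le n_1^q$.

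Fix $E\in I$, and suppose (5.1) holds at all scales in $[n_1,n)$. Then
$$L(E+i\eta_{n_1})-L(E+i\eta_n)\le\sum_{k=n_1}^{n-1}k^{-2}\log(\eta_k/\eta_{k+1})\le\gamma.$$
This gives the second inequality of (5.1) at scale $n$.

The first inequality needs proof only when $n>n_1^q$. Put $k=\lfloor n^{1/q}\rfloor\in[n_1,n)$. Then $\eta_n\le e^{-4\gamma k}$, so (5.2) at scale $k$ gives $\nu(E,\eta_n)\le2e^{-k^\sigma}\le n^{-2}$. ∎

## 6. Intervals in the spectrum

Assume also that $\alpha$ satisfies Proposition 2. For $F$ with $F$ and $\partial_xF$ continuous, put
$$DF=\sum_{j\in\mathbb Z}\mathbb E[F\phi(y_j)].$$
The series converges absolutely, and for every $K\ge1$,
$$|DF|\le C\big(K\|F\|_1+K^{-1/2}\|\partial_xF\|_2\big),\tag{6.1}$$
$$|DF|\le C\big(K\|F\|_1+K^{-1/3}\|\partial_xF\|_1\big).\tag{6.2}$$
To see this, bound the terms $|j|\le K$ trivially. For the others use
$$\mathbb E[Fe(-ly_j)]=(2\pi ilj)^{-1}\mathbb E[\partial_xF\,e(-ly_j)].$$
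Bessel's inequality gives absolute convergence and (6.1). Partial summation and Weyl's bound $\sup_s|\sum_{j=1}^Ke(l\alpha j^2+sj)|\le CK^{2/3}$ give (6.2). Note that $D1=0$ and $D(F\circ T)=DF$.

Let $z=E+i\eta$. The Combes–Thomas estimate
$$|(H-z)^{-1}(i,j)|\le C\eta^{-1}e^{-c\min(\eta,1)|i-j|}\tag{6.3}$$
shows that $\partial_xg_z$ is continuous, and that $|\partial_xg_z|\le C\eta^{-4}$ for $\eta\le1$.

Decoupling $[0,n-1]$ is a rank-four perturbation, so $\operatorname{tr}G_n(z)=\sum_{t<n}g_z\circ T^t+O(1/\eta)$. By (2.1), $-\Phi_n'(z)$ differs by $O(\eta^{-1}n^{-1/2})$ from a Fejér mean of the series $Dg_z$. Therefore
$$\Phi'(z)=-Dg_z.\tag{6.4}$$

**Proposition 8.** *On an interval $I$ as in Proposition 7, $\Phi(E+i\eta)$ converges uniformly as $\eta\downarrow0$.*

*Proof.* Let $E\in I$ and let $\eta$ be small. Put
$$\tau=\log(1/\eta),\qquad n=\lceil\tau^{2/\sigma}\rceil,\qquad m=2n+1,\qquad \Lambda=[-m,m].$$
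By (1.3) and (1.2),
$$|G_\Lambda(0,m;z)|=\frac{|G_\Lambda(0,0;z)|}{|P_{[1,m]}(z)|}\le\frac{C\eta^{-3}}{\|A_m(E,T\omega)\|},$$
and similarly at $-m$. By Lemma 6, both entries are at most $C\eta^{-3}e^{-\gamma n}$ outside a set of measure $2e^{-\tau^2}$.

Let $h$ be $G_\Lambda(0,0;z)$ computed with $f$ replaced by its Fourier truncation of degree $n$. The truncation error is $O(e^{-cn})$, so the resolvent identity gives
$$\|g_z-h\|_1\le e^{-\tau^2/2}.$$
Also $|\partial_xh|\le Cm\eta^{-2}\le C\eta^{-4}$. Applying (6.1) with $K=\eta^{-8}$ gives $|D(g_z-h)|\le C$.

For fixed $y$, the real and imaginary parts of $h$ are bounded by $1/\eta$ and are ratios of trigonometric polynomials in $x$ of degree $O(n^3)$. Unless constant, they take each value $O(n^3)$ times. Hence $\eta\|\partial_xh\|_1\le Cn^3$.

By (5.2) at scale $\lfloor\tau/(4\gamma)\rfloor$, we have $\eta\|h\|_1\le Ce^{-c\tau^\sigma}$. Apply (6.2) to $h$ with $K=e^{c\tau^\sigma/2}$. With (6.4), this gives
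$$\eta|\Phi'(E+i\eta)|\le Ce^{-c'\tau^\sigma},$$
uniformly on $I$. The right side is integrable with respect to $d\tau=-d\eta/\eta$. ∎

Almost every $E_0\in W^\phi$ satisfies Proposition 7 and has $\operatorname{Im}\Phi(E_0+i0)\ne0$. By Proposition 8, $\operatorname{Im}\Phi(E+i0)\neq0$ on a neighbourhood of $E_0$. By Lemma 3, that neighbourhood meets no gap. We conclude:

> **(★)** Almost every point of $W^\phi$ lies in an open interval $I\subset\Sigma$ on which the conclusions of Proposition 7 hold.

## 7. Localization and the proof of Theorem A

The next lemma is a version of the Bourgain–Goldstein lemma on steep lines.

**Lemma 9.** *Let $\Omega\subset\mathbb T^2$ have area at most $\delta>0$, and let each horizontal section consist of at most $B$ intervals. Put $X_k=\{s:(s,ks+c_k)\in\Omega\}$, with arbitrary $c_k$. Then*
$$\sum_{K\le|k|\le8K}|X_k|\le B/K+CK^3\sqrt\delta.$$

*Proof.* Put $r=\sqrt\delta$. We may assume $8Kr<1$. The set $\{(s+u,ks+c_k):s\in X_k,\ 0\le u\le r\}$ has area $|k|r|X_k|$. All these sets lie in $\Omega+[0,r]\times\{0\}$, which has area at most $\delta+Br$.

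Any two of them intersect in area at most $64K^2r^2$, because $v-ks$ and $v-k's$ are independent and uniform for $(s,v)\in\mathbb T^2$ and $k\neq k'$. Hence $Kr\sum|X_k|\le\delta+Br+CK^4r^2$. ∎

**Proposition 10.** *Fix $\gamma>0$. For almost every $(\alpha,\omega)$ the following holds. If (5.1) holds throughout an open interval $I\subset[-R,R]$ for all large $n$, then every polynomially bounded solution of $H\psi=E\psi$ with $E\in I$ decays exponentially.*

*Proof.* Call a quantity *negligible* if it decays faster than every power of $n$.

*Step 1: the resonant set.* Let $\mathcal B_n(\alpha,E)$ be the set of phases that are not $2$-good at scale $n$ for the polynomial approximation (P). It is semialgebraic of degree $\le n^C$, jointly in all variables. By stability, it contains no $1$-good phase, and phases outside it are $3$-good at all energies within $e^{-4\gamma n}$ of $E$.

Call $(\alpha,E)$ *regular* at scale $n$ if $|E|\le R$ and $\mathcal B_n(\alpha,E)$ contains no square of side $e^{-n^\sigma/3}$. This condition is semialgebraic, and by (S) it makes $|\mathcal B_n(\alpha,E)|$ negligible. By Lemma 6 it holds for all $E\in I$ and large $n$.

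Fix a large absolute integer $p$. Let $\mathcal S_n$ be the set of $(\alpha,\omega,\omega')$ for which there are an integer $b\in[n^p,2n^p]$ and an eigenvalue $E'$ of the polynomial approximation to $H_{(-b,b)}(\alpha,\omega)$ such that $(\alpha,E')$ is regular and $\omega'\in\mathcal B_n(\alpha,E')$. This set has degree $\le n^C$. Its fibres over $(\alpha,\omega)$ have measure at most a negligible $\varepsilon>0$.

Put $K=n^{p'}$, with $p'$ a sufficiently large absolute integer. We claim that for almost every $(\alpha,\omega)$ and all large $n$,
$$(\alpha,\omega,T^k\omega)\notin\mathcal S_n\qquad(K\le|k|\le4K).\tag{7.1}$$

*Step 2: excluding frequencies.* Fix $y$ and put
$$\Omega(\alpha,t)=\{(x,y'):(\alpha,x,y,\{x+t\},y')\in\mathcal S_n\}.$$
Then $\int|\Omega(\alpha,t)|\,dt\le\varepsilon$. Let $\Theta$ be the set of $(\alpha,t)$ for which $\Omega(\alpha,t)$ contains a square of side $\varepsilon^{1/4}$. It has degree $\le n^C$, and its section at each $\alpha$ has measure at most $\sqrt\varepsilon$. Outside $\Theta$, (S) bounds $|\Omega(\alpha,t)|$ by a negligible $\delta>0$.

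By Lemma 9, the set of $\alpha$ with $(\alpha,\{2k\alpha\})\in\Theta$ for some $K\le|k|\le4K$ has measure at most $n^C/K$. By Borel–Cantelli, almost every $\alpha$ avoids these sets for all large $n$. Fix such an $\alpha$ of Roth type.

*Step 3: excluding phases.* Let $X_k$ be the set of $x$ violating (7.1) at $k$:
$$X_k=\{x:(x,\{y+kx+k^2\alpha\})\in\Omega(\alpha,\{2k\alpha\})\}.$$
Lemma 9 gives $|X_k|\le n^C/K$ for each $k$. We need a better bound for most $k$.

Call a slope *present* at $t$ if $\Omega(\alpha,t)$ contains a segment with that slope and horizontal length $K^{-3}$. The graph defining $X_k$ meets $\Omega(\alpha,\{2k\alpha\})$ in at most $n^CK$ segments. So $|X_k|\le n^CK^{-2}$ unless $k$ is present at $\{2k\alpha\}$.

Let $(\alpha,t)\notin\Theta$. Suppose there were $K^4$ present slopes, mutually separated by $K^{-4}$. Thicken the corresponding segments vertically by $\delta$. Each resulting parallelogram has area $K^{-3}\delta$, and any two intersect in area at most $K^4\delta^2$. Their union therefore has area at least $K\delta-K^{12}\delta^2$. It lies in the vertical thickening of $\Omega(\alpha,t)$, which has area at most $n^C\delta$. This is impossible for large $p'$ and $n$. So the present slopes form a set of measure at most $2$.

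Consequently the set
$$\{(t,s)\in[0,1]\times[-4,4]:Ks\text{ is present at }t\}$$
has area $O(1/K)$ and degree $\le n^C$. By (E), only $O_\alpha(n^CK^{1-c})$ integers $|k|\le4K$ are present at $\{2k\alpha\}$. Thus $\sum_k|X_k|\le C_\alpha n^CK^{-c}$, which is summable in $n$. Borel–Cantelli and Fubini prove (7.1).

*Step 4: decay.* Let $\psi\ne0$ be a polynomially bounded solution at $E\in I$, and let $n$ be large. Since $p$ is large, Lemma 6 and (E) provide $b\in[n^p,2n^p]$ with both $T^{b}\omega$ and $T^{-b}\omega$ outside $\mathcal B_{5n}(\alpha,E)$.

Green's formula gives $|\psi(\pm b)|\le e^{-5\gamma n+O(\log n)}$. The restriction of $\psi$ to $(-b,b)$ is thus an approximate eigenvector whose norm is bounded below. So the polynomial approximation to $H_{(-b,b)}$ has an eigenvalue $E'$ with $|E'-E|\le e^{-4\gamma n}$. Since $E'\in I$, the pair $(\alpha,E')$ is regular.

By (7.1) and stability, $T^k\omega$ is $3$-good at energy $E$ whenever $K\le|k|\le4K$. For these $k$,
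$$|\psi(k)|\le3e^{-\gamma n}\max_{|j-k|\le n+1}|\psi(j)|.$$
Iterating $\lfloor K/(n+1)\rfloor$ times gives $|\psi(k)|\le e^{-\gamma K/2}$ for $2K\le|k|\le3K$. As $n$ varies these ranges cover all large $|k|$, so eventually $|\psi(k)|\le e^{-\gamma|k|/6}$. ∎

**Proof of Theorem A.** Let $\mathcal A(f)$ consist of the Roth-type $\alpha$ that satisfy Proposition 2 and, for almost every $\omega$, satisfy Proposition 10 for all rational $\gamma>0$. This set has full measure.

By the Schnol–Berezanskii theorem, spectrally almost every energy admits a nonzero polynomially bounded solution. Hence for $\alpha\in\mathcal A(f)$ the intervals in (★) are localization intervals. At least one exists, by Proposition 5. ∎

## 8. Proof of Theorem B

Suppose the theorem fails. Then there are nonzero $\lambda_i\to0$ with $\alpha\in\mathcal A(\lambda_if)$ for which $J$ contains no localization interval. Write $\Phi_\lambda$ for the function $\Phi$ associated with $\lambda f$. By (★) and Proposition 5, for every test function, $\Phi_{\lambda_i}^2$ continues analytically across $J$ and is real there.

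**Expansion in $\lambda$.** Write $z=\zeta+\zeta^{-1}$ with $|\zeta|<1$. The free resolvent is $G_0(i,j)=g_0\zeta^{|i-j|}$, where $g_0=(\zeta-\zeta^{-1})^{-1}$. With $V(j)=f(y_j)$,
$$g_z=\big(G_0-\lambda G_0VG_0+\lambda^2(G_0V)^2G_0-\lambda^3(G_0V)^3(H-z)^{-1}\big)(0,0).$$
By (6.3), the three nonconstant coefficients and their $x$-derivatives are $O(\eta^{-2}+\eta^{-p})$ for some integer $p\ge2$, uniformly for $|\lambda|\le1$.

Apply $D$, using (6.1), its $T$-invariance and $G_0'=G_0^2$. Then integrate (6.4) from $i\infty$. This gives
$$\Phi_\lambda=\lambda c_1+\lambda^2c_2+O\big(|\lambda|^3(1+\eta^{-p})\big),$$
where $c_1,c_2=O(1+\eta^{-p})$ and
$$c_1=g_0\int f\phi,\qquad c_2=-\tfrac12g_0^2\sum_{s\in\mathbb Z}\beta_s\zeta^{2|s|},\qquad \beta_s=D\big(f(y_0)f(y_s)\big).$$
The $\beta_s$ are real, and $\beta_{-s}=\beta_s$.

**Passing to the limit.** Since $g_0^2=(z^2-4)^{-1}$, the functions
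$$F_i=\lambda_i^{-3}\big(\Phi_{\lambda_i}^2-\lambda_i^2c_1^2\big)$$
are analytic across $J$ and real on $J$. They are bounded by $C(1+|\operatorname{Im}z|^{-2p})$.

They are also uniformly bounded near each $E\in J$. To see this, apply the maximum principle to $((z-E)^2-r^2)^{2p}F_i(z)$ on a small disc $|z-E|\le r$, on whose boundary $|(z-E)^2-r^2|=2r|\operatorname{Im}z|$. By Montel's theorem, their limit $2c_1c_2$ is analytic across $J$ and real on $J$.

Assume $\int f\phi\ne0$. On $J$, the value $g_0(E+i0)$ is nonzero and purely imaginary. Hence $\operatorname{Re}\sum_s\beta_sw^{|s|}$ extends continuously by zero to an arc of the unit circle, depending only on $J$. This function is the Poisson integral of the distribution $\sum_s\beta_se(s\theta)$, so
$$\sum_s\beta_se(s\theta)=0\quad\text{on that arc}.\tag{8.1}$$
The test functions with $\int f\phi\neq0$ span all test functions. By linearity, (8.1) therefore also holds for $\phi(t)=e(-lt)$, $l\ne0$.

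**A contradiction.** Choose $k_0>0$ with $\hat f(k_0)\ne0$, and take $l=2k_0$. The expectation of $e(ky_0+k'y_s-ly_j)$ vanishes unless $k+k'=l$ and $k's=lj$. Hence
$$\beta_s=\sum_{k+k'=l,\ \ l\mid k's}\hat f(k)\hat f(k')\,e(\alpha kk's^2/l),$$
and the series converges absolutely, uniformly in $s$.

In this sum $kk'=k_0^2$ only for $k=k'=k_0$, and that term occurs exactly when $s$ is even. Weyl's equidistribution theorem, applied on arithmetic progressions, therefore gives for each $t\in\mathbb Z$
$$\lim_{S\to\infty}\ \operatorname*{Avg}_{0\le s\le S,\ s\text{ even}}\ \beta_{s+t}\,e(-\alpha k_0s^2/2)=\hat f(k_0)^2\,\delta_{t,0}.\tag{8.2}$$

Take a smooth $\chi$ supported in the arc with $\int\chi=1$. Testing (8.1) against $\chi(\theta)e(-s\theta)$ gives $\sum_t\hat\chi(-t)\beta_{s+t}=0$ for all $s$. Multiply by $e(-\alpha k_0s^2/2)$ and average over even $s$. By (8.2) and dominated convergence, $\hat f(k_0)^2=0$. This contradicts the choice of $k_0$. ∎

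## References

The references and the account of prior work are from memory.

* [ABD] A. Avila, J. Bochi, D. Damanik, *Cantor spectrum for Schrödinger operators with potentials arising from generalized skew-shifts*, Duke Math. J. 146 (2009).
* [B1] J. Bourgain, *Green's Function Estimates for Lattice Schrödinger Operators and Applications*, Princeton, 2005.
* [B2] J. Bourgain, *On the spectrum of lattice Schrödinger operators with deterministic potential*, J. Anal. Math. 87 (2002).
* [B3] J. Bourgain, *Positive Lyapounov exponents for most energies*, Lecture Notes in Math. 1745 (2000).
* [BG] J. Bourgain, M. Goldstein, *On nonperturbative localization with quasi-periodic potential*, Ann. of Math. 152 (2000).
* [BGS] J. Bourgain, M. Goldstein, W. Schlag, *Anderson localization for Schrödinger operators on $\mathbb Z$ with potentials given by the skew-shift*, Comm. Math. Phys. 220 (2001).
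* [DS] P. Deift, B. Simon, *Almost periodic Schrödinger operators III*, Comm. Math. Phys. 90 (1983).
* [GSV] M. Goldstein, W. Schlag, M. Voda, *On the spectrum of multi-frequency quasiperiodic Schrödinger operators with large coupling*, Invent. Math. 217 (2019).
* [HLS] R. Han, M. Lemm, W. Schlag, *Effective multi-scale approach to the Schrödinger cocycle over a skew-shift base*, Ergodic Theory Dynam. Systems 40 (2020).
* [J] R. Johnson, *Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients*, J. Differential Equations 61 (1986).
* [K1] H. Krüger, *On the spectrum of skew-shift Schrödinger operators*, arXiv:1009.0913.
* [K2] H. Krüger, *Multiscale analysis for ergodic Schrödinger operators and positivity of Lyapunov exponents*, J. Anal. Math. 115 (2011).
* [S] B. Simon, *Kotani theory for one dimensional stochastic Jacobi matrices*, Comm. Math. Phys. 89 (1983).
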